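\documentclass[11pt,letterpaper]{article}

\title{Path-following complexity of Nash equilibrium in two-player games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PPAD}{\ensuremath{\mathsf{PPAD}}}
\newcommand{\PLS}{\ensuremath{\mathsf{PLS}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BR}{BR}
\DeclareMathOperator{\clip}{clip}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{oq}{Open Question}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{mtheo*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
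\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\maketitle
\begin{abstract}
We prove that the Lemke--Howson algorithm becomes a quasi-polynomial approximation scheme once every action receives a small random bonus. On every $N\times N$ game it then finds an $\epsilon$-Nash equilibrium in $N^{O(\log N\log\log N/\epsilon^2)}$ expected pivots, which is nearly optimal among all algorithms under the exponential time hypothesis for \PPAD. Using the same perturbation, we show that approximate Nash equilibrium belongs to the communication analog of \PPAD, answering a question raised by Babichenko and Rubinstein, and that it is complete for this class at $\epsilon=1/\log N$. At $\epsilon=1/\poly(N)$ the problem is outside the class, even for potential games.
\end{abstract}

\setcounter{page}{0}
\thispagestyle{empty}
\newpage

\section{Introduction}

The Lemke--Howson algorithm~\cite{LH} is the classical method for finding a Nash equilibrium of a two-player game. It pivots along a path whose far end has to be an equilibrium. This argument is a prototype for the class \PPAD~\cite{Pap}, which captures the complexity of the problem~\cite{DGP,CDT}.

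For general games, the known results about this path are negative. It can be exponentially long~\cite{SvS}, and predicting its endpoint is $\mathsf{PSPACE}$-complete~\cite{GPS}. Random noise in the entries of the input makes the simplex method fast~\cite{ST}, but it leaves Nash equilibrium \PPAD-hard~\cite{CDT}, even when the noise has constant magnitude~\cite{BBHR}.

An \emph{approximate} equilibrium can be found in time $N^{O(\log N/\epsilon^2)}$~\cite{LMM}, by an argument of a different kind. One takes an exact equilibrium, samples from it to see that a sparse approximate equilibrium exists, and then tries all sparse profiles. The sampling shrinks the endpoint of the path and says nothing about the path itself. In their work on potential games, Babichenko and Rubinstein~\cite[Section 1.2]{BR20} point out a precise form of this gap. The communication analog of \PPAD\ consists of the problems that can be solved by following a path whose vertices have polylogarithmic descriptions. Whether two-player Nash equilibrium is such a problem was open, even for constant $\epsilon$.

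In this paper we show that there is a short path through sparse profiles, and that the Lemke--Howson algorithm finds it. The only change is made before the first pivot: each player adds an independent random bonus to each of her \emph{actions}.

\begin{mtheo*}[Informal, see Theorems~\ref{theo:lh}--\ref{theo:pot} and Corollary~\ref{cor:qptas}]\hfill
\begin{description}
\item[Lemke--Howson] In any $N\times N$ game with payoffs in $[0,1]$, add to every action an independent Gumbel bonus of scale $\sigma\le 1$. The expected number of pivots is then at most
\[
\big(O(\min\{\log N,\,1/\sigma\})\big)^{1/\sigma^2}.
\]
In particular, $N^{O(\log N\log\log N/\epsilon^2)}$ expected pivots yield an $\epsilon$-well-supported equilibrium of the original game.
\item[Communication \PPAD] Finding an $\epsilon$-Nash equilibrium is in communication \PPAD\ for every $\epsilon\ge1/\polylog(N)$. For $\epsilon=1/\log N$ it is complete for this class.
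\item[Potential games] For some $\epsilon=1/\poly(N)$, finding a (possibly mixed) $\epsilon$-Nash equilibrium of a two-player potential game is not in communication \PPAD.
\end{description}
\end{mtheo*}

We are not aware of any earlier subexponential bound for a pivoting algorithm that finds an $\epsilon$-Nash equilibrium of an arbitrary game, for small constant $\epsilon$.

\begin{remark}[Optimality]
The exponent $2$ of $1/\sigma$ is the right one. Rubinstein~\cite{Rub16} showed that, under the exponential time hypothesis for \PPAD, there is a constant $\epsilon$ for which $\epsilon$-Nash equilibrium requires time $N^{\log^{1-o(1)}N}$. Take $\sigma=\Theta(1/\log N)$. Under the randomized form of the hypothesis, it follows that \emph{no} algorithm solves perturbed games in time $\poly(N)\exp(\sigma^{-2+\delta})$, for any constant $\delta>0$. Unconditionally, our bound also counts all the equilibria of the perturbed game, and there can be $\exp(\Omega(\sigma^{-2}))$ of them (Proposition~\ref{pro:many}). We do not improve on the running time of exhaustive search: our exponent is larger by a factor of $\log\log N$.
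\end{remark}

\subsection{Random bonuses and game theory}

Adding an independent Gumbel term to the utility of each alternative is the standard random utility model of discrete choice~\cite{McF}. In a quantal response equilibrium~\cite{MP}, a player responds to the opponent's behavior averaged over these terms. Here the bonuses are drawn once, and we study the \emph{exact} equilibria of the resulting game. The perturbation is uncoupled, does not depend on the payoffs, and preserves the property of being a potential game.

For constant $\sigma$ it is easy to see that the bonuses help, because all but about $e^{1/\sigma}$ actions become dominated. This gives a bound that is doubly exponential in $1/\sigma$. It gives nothing in the regime $\sigma\approx\epsilon/\log N$, where all the bonuses are within $\epsilon$ of each other.

The shape of the noise matters. Suppose that the bonuses were uniform in $[0,\sigma]$, and replace every action by polynomially many copies. The best copy of each action would receive a bonus within $1/\poly(N)$ of $\sigma$, so the problem would remain \PPAD-hard by~\cite{CDT}. The Gumbel distribution is immune to this, since a maximum of independent Gumbel variables is again Gumbel with the same scale.

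\subsection{Complexity theory context}

Sparse approximate equilibria go back to~\cite{Alt,LMM}. Conditional lower bounds on the time to find them appear in~\cite{Rub16}, and more recently in~\cite{Gol}. Positive results on exact equilibria under randomness are known for games whose payoffs are entirely random~\cite{BVV}. In our setting the $2N^2$ payoffs are adversarial, and only $2N$ numbers are random.

Finding an approximate Nash equilibrium requires $\poly(N)$ communication~\cite{BR17,GR18}. In potential games the same holds for pure equilibrium~\cite{BDN}, and for mixed equilibrium with polynomially small error~\cite{BR20}. The bounds for mixed equilibria are proved by reductions \emph{from} End-of-Line. Membership in communication \PPAD~\cite{GKRS} asks for a reduction in the opposite direction. The usual proofs of membership in \PPAD\ do not provide one, because a single vertex of their graphs takes $\Omega(N)$ bits to describe.

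In the computational model, mixed equilibrium in succinct potential games lies in $\PPAD\cap\PLS$, and it is complete for this class in congestion games~\cite{FGHS,BR21} and in network coordination games~\cite{APY}. The containment carries over to communication for many-player binary-action potential games~\cite{BR20}. Our last theorem shows that it fails for two players.

\subsection{Techniques}

The closest earlier result that we know concerns linear programming. Kelner and Spielman~\cite{KS} perturb the right-hand sides of the constraints by exponential variables, and bound the number of edges of a two-dimensional shadow of the polytope. The Lemke--Howson path is not such a shadow, and it has no evident measure of progress. We therefore count \emph{all} the vertices that it could visit.

\subsubsection*{Counting vertices}
Consider for simplicity the equilibria with supports of size $k$. A change of variables, as in the study of random games~\cite{MB}, expresses their expected number as an integral. For Gumbel bonuses the integrand is a product of logit choice probabilities, and the expected number is at most
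\begin{equation}\label{eq:informal}
\left(\frac{O(1)}{\sigma^2k}\right)^{k}\cdot\sum_{I,J}\Prob[I\mid J]\,\Prob[J\mid I].
\end{equation}
Here $I$ is a list of $k$ rows and $J$ is a list of $k$ columns. The term $\Prob[I\mid J]$ is the probability that $k$ independent logit responses to a mixture of $J$ produce $I$, and vice versa. The first factor in~\eqref{eq:informal} decays quickly once $k\gg1/\sigma^2$. The difficulty is the sum. It is circular, since each list is drawn given the other, and the obvious bound on it is $N^k$.

\subsubsection*{Breaking the circularity}
We compare the summand with a genuine probability distribution, which generates the two lists together, a few entries at a time. Each new row is a logit response to a \emph{sample} of the columns that were already generated, and vice versa. Responding to $t$ samples in place of the true mixture costs only $O(1/(\sigma^2t))$ in expected log-likelihood. The total cost is thus a harmonic sum, and this is where the $\log\log N$ comes from. Revealing entries in a random order is familiar from the entropy proof of Br\'egman's theorem~\cite{Rad}.

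\subsubsection*{Communication complexity}
In a protocol, each player has to fix her bonuses without seeing the other's payoffs. We show that she can choose them so that \emph{every} mixed strategy of the opponent has only $\polylog(N)$ best responses. The proof combines the sampling of~\cite{Alt,LMM} with the fact that exponential shifts rarely create many near-ties, which is used for graph decompositions in~\cite{MPX}. All the vertices of the path then have short names, and each pivot is computed by a single player.

\subsection*{Open problems}

\begin{oq}[The $\log\log N$ factor]
Is there a pivoting algorithm that finds an $\epsilon$-Nash equilibrium in $N^{O(\log N/\epsilon^2)}$ pivots?
\end{oq}

\begin{oq}[Fine-grained communication \PPAD]
For constant $\epsilon$ our protocol has cost $O(\log^5N)$, whereas an approximate equilibrium can be described with $O(\log^2N)$ bits. What is the optimal cost?
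\end{oq}

\subsubsection*{Roadmap}
Section~\ref{sec:pre} recalls the Lemke--Howson algorithm and communication \PPAD. Section~\ref{sec:lh} bounds the length of the path. Section~\ref{sec:cc} proves membership and completeness in communication \PPAD, and Section~\ref{sec:pot} treats potential games.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $[N]=\{1,\dots,N\}$ and assume $N\ge3$. The set of distributions over $S$ is $\Delta(S)$, and $e_j$ is the point mass at $j$. A game is a pair $A,B\in[0,1]^{N\times N}$, where Alice chooses a row and knows $A$, and Bob chooses a column and knows $B$.

A profile $(x,y)$ is an \emph{$\epsilon$-Nash equilibrium} if no player gains more than $\epsilon$ by deviating. It is \emph{$\epsilon$-well-supported} if every action in either support is within $\epsilon$ of a best response. We use two standard facts.

\begin{fact}[Pruning]\label{fact:prune}
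Given an $\epsilon$-Nash equilibrium, let each player delete her actions that are more than $\sqrt\epsilon$ worse than a best response, and renormalize. The result is $3\sqrt\epsilon$-well-supported.
\end{fact}
Indeed, each player deletes mass at most $\sqrt\epsilon$, so the payoff of each action changes by at most $\sqrt\epsilon$.

\begin{fact}[Sampling~\cite{Alt,LMM}]\label{fact:sample}
For every $y\in\Delta([N])$ and every integer $t>\ln(2N)/(2\delta^2)$, there is an average $\hat y$ of $t$ point masses in $\supp(y)$ such that $\|A(y-\hat y)\|_\infty\le\delta$.
\end{fact}
This follows from Hoeffding's inequality and a union bound over the rows.

\subsection{Perturbed games}
Given bonuses $g,h\in\Real^N$, the \emph{perturbed game} has payoffs $\tilde A_{ij}=A_{ij}+g_i$ and $\tilde B_{ij}=B_{ij}+h_j$. We denote its sets of pure best responses by $\BR_A(y)$ and $\BR_B(x)$. In the \emph{$\sigma$-perturbed game} the $2N$ bonuses are independent, with distribution function
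\[
G(s)=\exp(-e^{-\beta s}),\qquad\text{where }\beta:=1/\sigma .
\]
The \emph{spread} of $g$ is $\max_ig_i-\min_ig_i$. If both spreads are at most $\epsilon$, every equilibrium of the perturbed game is $\epsilon$-well-supported in $(A,B)$. A union bound over the events $g_i>2\sigma\ln N$ and $g_i<-\sigma\ln N$ gives
\begin{equation}\label{eq:spread}
\Prob[\text{the spread of $g$ is at most }3\sigma\ln N]\ \ge\ 1-1/N-Ne^{-N}\ \ge\ 1/2 .
\end{equation}

The bonuses $g$ are \emph{nondegenerate} if $|\BR_A(y)|\le|\supp(y)|$ for all $y$, and similarly for $h$. This holds almost surely: if $k+1$ given rows tie against some mixture of $k$ given columns, their bonuses lie in a fixed affine subspace of dimension at most $k$.

\subsection{The Lemke--Howson algorithm}\label{sec:lhdef}
We follow~\cite{vS}. Assume nondegeneracy, and let each player add a constant that makes her payoffs positive. Alice's and Bob's polytopes are, respectively,
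\[
Q=\{y\ge0:\tilde Ay\le\one\}\qquad\text{and}\qquad P=\{x\ge0:\tilde B^{\top}x\le\one\}.
\]
Exactly $N$ constraints are tight at each vertex of either polytope. After rescaling, the nonzero vertices of $Q$ are the mixed strategies $y$ with $|\BR_A(y)|=|\supp(y)|$. Such a vertex is determined by its \emph{name} $(\BR_A(y),\supp(y))$, and the origin has the name $(\emptyset,\emptyset)$. The same applies to $P$.

The \emph{labels} are the $N$ rows and the $N$ columns. Row $i$ labels the constraints $x_i\ge0$ and $(\tilde Ay)_i\le1$. Column $j$ labels $y_j\ge0$ and $(\tilde B^\top x)_j\le1$. Fix a label $r$. A vertex of $P\times Q$ is \emph{$r$-complete} if every label other than $r$ appears on a tight constraint. There are two kinds of $r$-complete vertices.
\begin{itemize}
\item The label $r$ appears as well. These vertices are the origin and the Nash equilibria. Each has one neighbor, reached by the pivot that releases the constraint labeled $r$.
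\item Some label appears twice. Each such vertex has two neighbors, reached by releasing either of these two constraints.
\end{itemize}
The $r$-complete vertices thus form disjoint paths and cycles. The Lemke--Howson algorithm with missing label $r$ follows the path that starts at the origin.

\subsection{Communication \PPAD}

\begin{definition}[\PPAD\ protocols, following~\cite{GKRS}]
A \emph{\PPAD\ protocol} consists of a set $V$, a vertex $v_0\in V$, and a deterministic protocol $\Pi_v$ for each $v\in V$. The transcript of $\Pi_v$ determines a successor $s(v)\in V$, a predecessor $p(v)\in V$, and an answer. There is an edge from $u$ to $v\ne u$ if $s(u)=v$ and $p(v)=u$. On every input, the answer must be correct at each vertex $v\neq v_0$ of total degree one. It must also be correct at $v_0$, unless $v_0$ has an outgoing edge and no incoming edge. The \emph{cost} is $\log_2|V|$ plus the maximal length of a protocol $\Pi_v$.
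\end{definition}

\emph{Communication \PPAD} is the class of problems that have \PPAD\ protocols of polylogarithmic cost. Reductions may use polylogarithmic communication and may increase $N$ quasi-polynomially.

\section{The Length of the Lemke--Howson Path}\label{sec:lh}

Throughout this section $\sigma\in(0,1]$ and $\Lambda:=\min\{\ln N,\beta\}$. Note that $1\le\Lambda\le\beta$.

\begin{theorem}\label{theo:lh}
There is an absolute constant $C$ such that for every game $(A,B)$ and every label $r$, the expected number of $r$-complete vertices of the $\sigma$-perturbed game is at most $(C\Lambda)^{1/\sigma^2}$. In particular, this bounds the expected number of Lemke--Howson pivots and the expected number of Nash equilibria.
\end{theorem}

\begin{corollary}\label{cor:qptas}
Let $\epsilon\in(0,1]$ and $\sigma=\epsilon/(3\ln N)$. Let each player redraw her bonuses until their spread is at most $\epsilon$. Then the Lemke--Howson algorithm returns an $\epsilon$-well-supported equilibrium of $(A,B)$ after at most $(4C\ln N)^{9\ln^2N/\epsilon^2}=N^{O(\log N\log\log N/\epsilon^2)}$ expected pivots.
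\end{corollary}
\begin{proof}
By~\eqref{eq:spread}, the redrawing conditions on an event of probability at least $1/4$. It therefore multiplies the expectation in Theorem~\ref{theo:lh} by at most $4$.
\end{proof}

The proof of the theorem uses the \emph{logit responses} of the unperturbed game,
\[
p_i(y)=\frac{e^{\beta(Ay)_i}}{\sum_{i'}e^{\beta(Ay)_{i'}}},\qquad
q_j(x)=\frac{e^{\beta(B^\top x)_j}}{\sum_{j'}e^{\beta(B^\top x)_{j'}}}.
\]

\subsection{The probability of a vertex}

For a $k\times k$ matrix $M$ with entries in $[0,1]$, let
$D(M)=\det\left(\begin{smallmatrix}M&\one\\ \one^\top&0\end{smallmatrix}\right)$.
Hadamard's inequality gives $|D(M)|\le(k+1)^{(k+1)/2}$.

\begin{lemma}\label{lem:vertex}
Let $S$ be a set of $k\ge1$ rows and $T$ a set of $k$ columns. Then
\[
\Prob[(S,T)\text{ is the name of a vertex of }Q]=\beta^{k-1}\,|D(A_{S,T})|\cdot\Ex_{y}\prod_{i\in S}p_i(y),
\]
where $y$ is uniform in $\Delta(T)$. The symmetric statement holds for $P$.
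\end{lemma}

\begin{proof}
The event says that there are a strategy $y$ with support $T$ and a value $\lambda\in\Real$ such that
\[
g_i=\lambda-(Ay)_i\ \text{ for }i\in S,\qquad g_i<\lambda-(Ay)_i\ \text{ for }i\notin S .
\]
Parametrize $y$ by $k-1$ of its coordinates. The affine map $(y,\lambda)\mapsto(\lambda-(Ay)_i)_{i\in S}$ has Jacobian $|D(A_{S,T})|$. If the Jacobian is zero, the image is a null set and both sides vanish. Otherwise the map is injective, and we change variables. Since the density of a bonus is $\beta e^{-\beta s}G(s)$, the probability equals
\[
|D(A_{S,T})|\int\!\!\int\beta^k\prod_{i\in S}e^{\beta((Ay)_i-\lambda)}\cdot\exp\Big(-\sum_{i\in[N]}e^{\beta((Ay)_i-\lambda)}\Big)\,d\lambda\,dy .
\]
Substitute $u=\sum_{i\in[N]}e^{\beta((Ay)_i-\lambda)}$. The inner integral becomes
\[
\beta^{k-1}\prod_{i\in S}p_i(y)\int_0^\infty u^{k-1}e^{-u}\,du=\beta^{k-1}(k-1)!\prod_{i\in S}p_i(y).
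\]
Finally, $(k-1)!\,dy$ is the uniform probability measure on $\Delta(T)$.
\end{proof}

\subsection{Breaking the circularity}

We first bound the cost of responding to a sample.

\begin{lemma}\label{lem:loss}
Let $\hat y$ be the empirical distribution of $t\ge1$ independent samples from $y\in\Delta([N])$. For every row $i$,
\[
\Ex\ln\frac{p_i(y)}{p_i(\hat y)}\le\frac{\beta^2}{8t}
\qquad\text{and}\qquad
\ln\frac{p_i(y)}{1/N}\le\Lambda .
\]
The same bounds hold for $q$.
\end{lemma}

\begin{proof}
Let $\xi=A(\hat y-y)$. Each $\xi_i$ is an average of $t$ independent centered variables with range of length at most $1$. Hence $\Ex\xi_i=0$, and Hoeffding's lemma gives $\Ex e^{\beta\xi_i}\le e^{\beta^2/(8t)}$. By the definition of $p$,
\[
\ln\frac{p_i(y)}{p_i(\hat y)}=-\beta\xi_i+\ln\sum_{i'}p_{i'}(y)e^{\beta\xi_{i'}},
\]
so the first bound follows from Jensen's inequality. The second holds since $p_i(y)\le\min\{1,e^\beta/N\}$.
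\end{proof}

The next lemma is the main step. It allows one extra row $i_0$, which will be the missing label.

\begin{lemma}\label{lem:sum}
Let $k\ge1$ and $l\in\{k,k+1\}$. Fix a row $i_0$, and weights $x\in\Delta(\{0,\dots,k\})$ and $y\in\Delta([l])$. For lists $I=(i_1,\dots,i_k)\in[N]^k$ and $J=(j_1,\dots,j_l)\in[N]^l$, define
\[
x_I=\sum_{a=0}^kx_ae_{i_a},\qquad y_J=\sum_{b=1}^ly_be_{j_b},\qquad
W(I,J)=\prod_{a=1}^kp_{i_a}(y_J)\prod_{b=1}^lq_{j_b}(x_I).
\]
Then $\sum_{I,J}W(I,J)\le e^{4\Lambda+k}(8\Lambda)^{\beta^2}$.
\end{lemma}

\begin{proof}
Let $c_0=\Lambda$, and $c_t=\min\{\Lambda,\beta^2/(8t)\}$ for $t\ge1$.

\paragraph{A distribution over lists.}
A \emph{schedule} $\omega$ consists of positions $a_1,\dots,a_l\in\{0,\dots,k\}$ and $b_1,\dots,b_l\in[l]$. Given $\omega$, we generate $(I,J)$ in rounds $t=1,\dots,l$. The row $i_0$ is assigned from the start. In round $t$ we assign those of the entries
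\[
i_{a_t},\qquad i_t\ \ (\text{if }t\le k),\qquad j_{b_t},\qquad j_t
\]
that are still unassigned. They are drawn independently, as follows. If $c_{t-1}=\Lambda$, they are uniform in $[N]$. Otherwise the rows are drawn from $p(\hat y_{t-1})$ and the columns from $q(\hat x_{t-1})$, where
\[
\hat y_{t-1}=\frac1{t-1}\sum_{s<t}e_{j_{b_s}},\qquad \hat x_{t-1}=\frac1{t-1}\sum_{s<t}e_{i_{a_s}} .
\]
These averages involve only entries assigned before round $t$, and every entry of $I$ and $J$ is assigned exactly once. So the process defines a probability distribution $\mu_\omega$ on $[N]^k\times[N]^l$.

\paragraph{Comparison with $W$.}
Now fix $(I,J)$, and let the schedule be random: all positions are independent, with $a_t\sim x$ and $b_t\sim y$. The law of $\omega$ does not depend on $(I,J)$.

The quantity $\ln(W(I,J)/\mu_\omega(I,J))$ is a sum of one term for each entry. If $i_a$ is assigned in round $t$, its term is either $\ln(Np_{i_a}(y_J))$ or $\ln(p_{i_a}(y_J)/p_{i_a}(\hat y_{t-1}))$, according to the rule above. Condition on $a_1,\dots,a_l$. This fixes the round of every row entry, while $j_{b_1},j_{b_2},\dots$ remain independent samples from $y_J$. By Lemma~\ref{lem:loss}, the term of a row entry assigned in round $t$ has conditional expectation at most $c_{t-1}$. Each round assigns at most two rows, and $l-1\le k$, so the row terms contribute at most $2\sum_{t=0}^kc_t$ in expectation. Conditioning on $b_1,\dots,b_l$ instead gives the same bound for the columns. Hence
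\[
\ln W(I,J)\ \le\ 4\sum_{t=0}^kc_t+\Ex_\omega\ln\mu_\omega(I,J)\ \le\ 4\sum_{t=0}^kc_t+\ln\Ex_\omega\mu_\omega(I,J).
\]
Since $\Ex_\omega\mu_\omega$ is a probability distribution, $\sum_{I,J}W(I,J)\le\exp(4\sum_{t=0}^kc_t)$.

\paragraph{The harmonic sum.}
For $t\ge1$ we have $c_t\le\frac{\beta^2/4}{t+\beta^2/(8\Lambda)}$. Comparing with an integral,
\[
4\sum_{t=1}^kc_t\le\beta^2\ln\Big(1+\frac{8\Lambda k}{\beta^2}\Big)\le\beta^2\ln(8\Lambda)+\beta^2\ln\Big(1+\frac k{\beta^2}\Big)\le\beta^2\ln(8\Lambda)+k .
\]
Adding $4c_0=4\Lambda$ completes the proof.
\end{proof}

\subsection{Counting the vertices}

\begin{proof}[Proof of Theorem~\ref{theo:lh}]
By symmetry, assume that $r$ is a row. Let $(x^*,y^*)$ be an $r$-complete vertex. If $x^*=0$, all the column labels come from $y^*$, so $y^*=0$. If $y^*=0$, then $\supp(x^*)\subseteq\{r\}$. This accounts for two vertices. All the others satisfy, after rescaling,
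\[
\supp(x^*)\subseteq\BR_A(y^*)\cup\{r\},\qquad\supp(y^*)\subseteq\BR_B(x^*).
\]
Let $k=|\supp(y^*)|=|\BR_A(y^*)|$ and $l=|\supp(x^*)|=|\BR_B(x^*)|$. The two inclusions imply $l\in\{k,k+1\}$. Let $X_{k,l}$ be the number of $r$-complete vertices with these sizes.

We describe such a vertex by an ordering $I$ of $\BR_A(y^*)$, an ordering $J$ of $\BR_B(x^*)$, and two sets of positions. Setting $i_0=r$, these are a set $U\subseteq\{0,\dots,k\}$ of size $l$ that lists $\supp(x^*)$, and a set $U'\subseteq[l]$ of size $k$ that lists $\supp(y^*)$. A description determines the vertex, and each vertex has at least $k!\,l!$ descriptions. There are $\binom{k+1}{l}\binom lk=k+1$ choices of $(U,U')$.

A description prescribes the name of a vertex of $Q$ and the name of a vertex of $P$. The first event depends only on $g$ and the second only on $h$, so they are independent. By Lemma~\ref{lem:vertex}, the description is realized with probability at most
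\[
\beta^{k-1}(k+1)^{(k+1)/2}\cdot\beta^{l-1}(l+1)^{(l+1)/2}\cdot\Ex_{x,y}W(I,J),
\]
where the weights $x$ and $y$ are independent and uniform in $\Delta(U)$ and $\Delta(U')$. Sum over all $(I,J)$, and apply Lemma~\ref{lem:sum} to each value of the weights. This gives
\[
\Ex X_{k,l}\le(k+1)\,\gamma_k\gamma_l\,e^{4\Lambda+k}(8\Lambda)^{\beta^2},
\qquad\text{where }\gamma_k=\frac{\beta^{k-1}(k+1)^{(k+1)/2}}{k!}.
\]
We have $(k+1)^{(k+1)/2}\le\sqrt{2ek}\,k^{k/2}$ and $k!\ge\sqrt{2\pi k}\,(k/e)^k$, so $\gamma_k\le\beta^{-1}(e\beta/\sqrt k)^k$. It follows that $\gamma_k\gamma_l\le e\,(e^2\beta^2/k)^k$. Using $k+1\le2^k$ and $k^k\ge k!$,
\[
\Ex X_{k,l}\le e^{1+4\Lambda}(8\Lambda)^{\beta^2}\,\frac{(2e^3\beta^2)^k}{k!}.
\]
Summing over $k$ and $l$, the expected number of $r$-complete vertices is at most
$2+2e^{1+4\Lambda}(8\Lambda)^{\beta^2}e^{2e^3\beta^2}$. Since $1\le\Lambda\le\beta^2$, this is at most $(C\Lambda)^{\beta^2}$.
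\end{proof}

\begin{remark}[Finite precision]
The conditions in Lemma~\ref{lem:vertex} are affine in $g$. So there is an arrangement of $2^{O(N)}$ hyperplanes, on each open cell of which $g$ is nondegenerate and the names of the vertices of $Q$ are constant. Rounding the bonuses to $O(N+\log\beta)$ binary places keeps $g$ and $h$ in their cells, except with probability $2^{-4N}$. In the exceptional case the algorithm, with lexicographic tie-breaking, makes at most $2^{4N}$ pivots. The bound on the expected number of pivots therefore also holds with bonuses of polynomial bit length.
\end{remark}

The count in Theorem~\ref{theo:lh} is tight up to the factor $\log\Lambda$ in the exponent, even for potential games. The proof of the following proposition is in Appendix~\ref{ap:many}.

\begin{proposition}\label{pro:many}
For every small enough $\sigma$ there is a game with $A=B$ whose $\sigma$-perturbation has at least $e^{1/(7\sigma^2)}$ Nash equilibria in expectation.
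\end{proposition}

\section{Communication \PPAD}\label{sec:cc}

\begin{theorem}\label{theo:in}
For every $\epsilon\in(0,1]$, finding an $\epsilon$-well-supported equilibrium of an $N\times N$ game has a \PPAD\ protocol of cost $O(\log^5N/\epsilon^2)$.
\end{theorem}

\begin{theorem}\label{theo:hard}
Every problem with a \PPAD\ protocol of cost $c$ reduces, with $\poly(c)$ communication, to finding a $(1/\log N)$-Nash equilibrium of an $N\times N$ game with $N=2^{\poly(c)}$. Hence the latter problem is complete for communication \PPAD.
\end{theorem}

\subsection{Few best responses}

Theorem~\ref{theo:lh} shows that random bonuses are good for a given pair $(A,B)$. We now need bonuses that are chosen from $A$ alone and are good for every $B$.

\begin{lemma}\label{lem:few}
For every $A\in[0,1]^{N\times N}$ and $\epsilon\in(0,1]$ there are nondegenerate bonuses $g$ of spread at most $\epsilon/2$ such that $|\BR_A(y)|<K$ for all $y\in\Delta([N])$, where $K=O(\log^4N/\epsilon^2)$.
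\end{lemma}

\begin{proof}
Draw $g$ with scale $\sigma=\epsilon/(6\ln N)$. Let $t=\lfloor2\beta^2\ln(2N)\rfloor+1$ and $K=\lceil3t\ln N\rceil+6$. Suppose that some $y$ has $K$ best responses. By Fact~\ref{fact:sample} with $\delta=\sigma/2$, there is an average $\hat y$ of $t$ point masses against which $K$ rows are within $\sigma$ of the best perturbed payoff.

Fix such an average $\hat y$. The variables $\tau_i=\exp(-\beta((A\hat y)_i+g_i))$ are independent and exponentially distributed. The event above says that $K$ of them are at most $e\cdot\min_i\tau_i$. View each $\tau_i$ as the first arrival of its own Poisson process, and let $T_1<T_2<\cdots$ be the arrivals of the merged process. The event implies $T_K\le eT_1$. The ratio $T_1/T_K$ is distributed as the minimum of $K-1$ uniform variables in $[0,1]$, so this has probability $(1-1/e)^{K-1}$.

There are at most $N^t$ averages $\hat y$, and $N^t(1-1/e)^{K-1}<1/4$. By~\eqref{eq:spread} and almost sure nondegeneracy, a suitable $g$ exists.
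\end{proof}

\subsection{Membership}

\begin{proof}[Proof of Theorem~\ref{theo:in}]
Each player privately fixes bonuses as in Lemma~\ref{lem:few}. Then Alice knows $Q$ and Bob knows $P$. Fix a label $r$.

\paragraph{Vertices.}
Let $V$ consist of all quadruples of subsets of $[N]$ of size less than $K$, read as a name for a vertex of $Q$ and a name for a vertex of $P$. Then $\log|V|=O(K\log N)$. By Lemma~\ref{lem:few}, \emph{every} vertex of $P\times Q$ is represented in $V$. Let $v_0$ represent the origin.

In $\Pi_v$, each player first announces whether her name is that of a vertex of her polytope. If both are, the names show whether the vertex is $r$-complete. If either check fails, we set $s(v)=p(v)=v$. Otherwise $v$ has one or two neighbors, as in Section~\ref{sec:lhdef}. Each is reached by a pivot in a single polytope, whose owner announces the newly tight constraint with $O(\log N)$ bits.

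\paragraph{Directions.}
We use Shapley's orientation~\cite{Sha}. An \emph{arrangement} of an $r$-complete vertex places its $2N$ tight constraints in positions indexed by the labels, so that each position other than $r$ holds a constraint with that label. Its \emph{sign} is the sign of the determinant of the outward normals, taken in this order. The arrangements of a vertex correspond to its neighbors, by releasing the constraint in position $r$.

If a vertex has two arrangements, they differ by a transposition and have opposite signs. The arrangements at the two ends of a pivot also have opposite signs. Indeed, they agree outside position $r$, and the common normals are orthogonal to the edge. The two normals in position $r$ have inner products of opposite signs with the direction of the edge.

Normalize the signs so that the origin is positive, and direct every edge from its positive end to its negative end. Then $v_0$ is a source, and every vertex with two neighbors has one incoming and one outgoing edge. Up to a publicly known permutation, the matrix of normals is block diagonal, with one block known to each player. So a sign is computed with two bits of communication.

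\paragraph{Answers.}
A vertex $v\ne v_0$ of degree one is an equilibrium $(x,y)$ of the perturbed game. Alice knows $y$, since it is a vertex of her polytope. She announces the average $\hat y$ from Fact~\ref{fact:sample} with $\delta=\epsilon/4$, which takes $O(\log^2N/\epsilon^2)$ bits. Bob announces $\hat x$ in the same way. Every row in $\supp(\hat x)\subseteq\supp(x)$ is within $\epsilon/2$ of a best response to $y$ in $A$, and hence within $\epsilon$ of a best response to $\hat y$. The same holds for the columns.
\end{proof}

\subsection{Hardness}

This direction follows the known route through Brouwer's theorem and imitation games~\cite{RW,BR17,GR18}. We start from the following black-box embedding of End-of-Line, due to Rubinstein~\cite{Rub18} and building on~\cite{HPV}.

\begin{fact}\label{fact:brouwer}
There are constants $L$ and $\delta\in(0,1)$ with the following property. To every End-of-Line instance $(s,p)$ on $\{0,1\}^n$ one can associate a map $f:[0,1]^m\to[0,1]^m$, with $m=O(n)$, that is $L$-Lipschitz in $\|\cdot\|_\infty$. Each value $f(z)$ is determined by $\poly(n)$ queries to $s$ and $p$. Given $z$ with $\|f(z)-z\|_\infty\le\delta$, a solution of the instance can be found with $\poly(n)$ queries.
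\end{fact}

\begin{proof}[Proof of Theorem~\ref{theo:hard}]
The players first check that $v_0$ is a source; otherwise they are done. Apply Fact~\ref{fact:brouwer} to the graph of the protocol. At any public point, $f$ can then be evaluated to within $\delta/10$ by a protocol of $\ell=\poly(c)$ bits, in which the players speak alternately.

\paragraph{Splitting the map between the players.}
We construct a map $F$, each coordinate of which is known to one player. We use the averaging technique of~\cite{DGP,CDT}. Let $\clip$ denote truncation to $[0,1]$, and set $\rho=\delta/(10L)$ and $M=\lceil10m/\delta\rceil$.

For each \emph{shift} $u\in[M]$, consider the thresholds $\theta\in[0,1]$ of the form $(j+u/M)\rho$ with $j$ an integer. The \emph{comparisons} of this shift at $z$ are the numbers $\clip(\frac12+2M(z_i-\theta)/\rho)$, over all $i$ and $\theta$. The shift is \emph{clean} at $z$ if all its comparisons are $0$ or $1$. In that case they identify a cell of side at most $\rho$ that contains $z$. Each coordinate $z_i$ spoils at most one shift, so all but $m$ shifts are clean.

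For each shift add coordinates $w_{u,1},\dots,w_{u,\ell}$. They represent the transcript of evaluating $f$ at the center of the cell. The $t$-th bit of this transcript is a Boolean function, known to its speaker, of the comparisons and the earlier bits. (Define it arbitrarily when the comparisons identify no cell.) Let $F_{u,t}(z,w)$ be the multilinear extension of this function, applied to the comparisons and to $\clip(3w_{u,t'}-1)$ for $t'<t$. The output of the evaluation is a public function of the comparisons and the transcript, with values in $[0,1]^m$. Extend it in the same way, and let the $z$-part of $F$ be its average over the shifts.

The map $F:[0,1]^{m'}\to[0,1]^{m'}$ has dimension and Lipschitz constant $\poly(c)$. Suppose that $\|F(z,w)-(z,w)\|_\infty\le\delta/3$. For a clean shift, induction on $t$ shows that $\clip(3w_{u,t}-1)$ is exactly the $t$-th bit of the transcript. So each clean shift outputs a point within $L\rho+\delta/10=\delta/5$ of $f(z)$, and
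\[
\|f(z)-z\|_\infty\le\delta/3+\delta/5+m/M<\delta .
\]

\paragraph{The game.}
Assign each coordinate to a player who knows it. Let $F^A$ agree with $F$ on Alice's coordinates and with the identity on Bob's, and define $F^B$ symmetrically. The players choose points $a$ and $b$ in the grid of spacing $\eta$ in $[0,1]^{m'}$, with utilities
\[
1-\|a-F^A(b)\|_2^2/m'\qquad\text{and}\qquad1-\|b-F^B(a)\|_2^2/m' .
\]
Against a mixed strategy, Alice's utility is $-\|a-\Ex F^A(b)\|_2^2/m'$ plus a term that does not depend on $a$. So in an $\eta^2$-well-supported equilibrium her whole support is within $\sqrt{2m'}\,\eta$ of $\Ex F^A(b)$. The same holds for Bob.

Both supports therefore have diameter at most $\poly(c)\eta$, and any $a,b$ in them satisfy $a=F^A(b)$ and $b=F^B(a)$ up to an error of $\poly(c)\eta$. The first relation says that $a$ and $b$ nearly agree on Bob's coordinates, and the second says the same for Alice's. It follows that $\|F(a)-a\|_\infty\le\poly(c)\eta$, which is at most $\delta/3$ for a suitable $\eta=1/\poly(c)$.

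Finally, duplicate actions until $\log N\ge9/\eta^4$. Given a $(1/\log N)$-Nash equilibrium, the players prune it as in Fact~\ref{fact:prune}, and Alice announces a point of her support. They then recover a solution by Fact~\ref{fact:brouwer}. Completeness follows together with Theorem~\ref{theo:in}.
\end{proof}

\section{Potential Games}\label{sec:pot}

A potential game has a pure equilibrium, which can be named and verified with $O(\log N)$ bits. One might therefore hope to remove the dependence on $\epsilon$ from Theorem~\ref{theo:in} for these games. We show that this is impossible.

\begin{theorem}\label{theo:pot}
There is a constant $\kappa$ such that every \PPAD\ protocol for finding an $N^{-\kappa}$-Nash equilibrium of $N\times N$ potential games has cost $N^{\Omega(1)}$.
\end{theorem}

In the \emph{monotone Karchmer--Wigderson problem}~\cite{KW} of a monotone Boolean function $\varphi$, Alice holds $X\in\varphi^{-1}(1)$ and Bob holds $Y\in\varphi^{-1}(0)$. They must find $i$ with $X_i=1$ and $Y_i=0$.

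A \emph{monotone span program} over $\mathbb F_2$ consists of a target vector and a list of vectors labeled by variables. It accepts an input if the vectors whose variables equal $1$ span the target. Its size is the length of the list. Pitassi and Robere~\cite{PR} proved the following separation.

\begin{fact}\label{fact:pr}
There are monotone functions of $n$ variables that have monotone circuits of size $\poly(n)$, but whose monotone span programs over $\mathbb F_2$ have size $2^{n^{\Omega(1)}}$.
\end{fact}

\begin{lemma}\label{lem:kw}
If $\varphi$ has a monotone circuit of size $s$, then its monotone Karchmer--Wigderson problem reduces to finding a $1/\poly(s)$-Nash equilibrium of a potential game with $\poly(s)$ actions. The game is constructed without communication, and the answer is recovered with $O(\log s)$ bits.
\end{lemma}

\begin{proof}
By adding gates of fan-in one, we may assume that the circuit has layers $0,\dots,d$ with $d\ge2$. The output is in layer $0$ and the variables are in layer $d$. The other layers alternate between OR gates (even layers) and AND gates (odd layers). We direct each wire from a gate to its input in the next layer. Call a node \emph{good} if it evaluates to $1$ on $X$ and to $0$ on $Y$.

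\paragraph{Actions.}
Alice's actions are the wires that leave OR gates, and Bob's are the wires that leave AND gates. For each OR gate that is $1$ on $X$, Alice \emph{marks} one wire to an input that is $1$ on $X$. For each AND gate that is $0$ on $Y$, Bob marks one wire to an input that is $0$ on $Y$. Thus every gate has at most one marked outgoing wire. A good gate has exactly one, and it leads to a good node. The output gate is good; let $w_0$ be its marked wire. Pad both action sets to size $N$ with unmarked dummy actions.

\paragraph{Utilities.}
Let $\eta=1/(10Nd)$. Two wires are \emph{adjacent} if one enters the gate that the other leaves. If the chosen wires are adjacent at a gate of layer $j$, both players receive $j$. Otherwise both receive $0$. In addition, a player pays $d+1$ for choosing an unmarked action, and Alice receives $2\eta$ for choosing $w_0$. Each utility is the common term plus a function of the player's own action, so the sum of these three terms is a potential.

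\paragraph{Equilibrium analysis.}
Consider an $\eta$-well-supported equilibrium. Both players have marked wires, so they play only marked wires.

We claim that each player's best response yields at least $1/N$. Alice's most likely wire has payoff at least $2\eta-\eta>0$. So it is either $w_0$ or adjacent to a wire that Bob plays. In both cases it is adjacent to a marked wire of Bob, which gives him at least $1/N$. Consequently Bob's most likely wire has positive payoff. It is therefore adjacent to a marked wire of Alice, which gives her at least $1/N$.

Let $w$ be a wire closest to the output in the union of the two supports, and say that it enters layer $j$. No played wire precedes $w$, yet its payoff is at least $1/N-\eta>2\eta$. So $w$ is followed by a marked wire $w'$, which the opponent plays with some probability $\pi>0$. The payoff of $w$ is at most $j\pi+2\eta$, and hence
\[
\pi\ge(1/N-3\eta)/d>3\eta .
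\]
The gate between $w$ and $w'$ lies on a marked wire of each player, so it is good. Thus $w'$ enters a good node. If this node were a gate, its marked wire would give the owner of $w$ at least $(j+1)\pi>j\pi+3\eta$, contradicting the equilibrium condition for $w$. So $w'$ enters a good variable.

Rescale the payoffs to $[0,1]$. By Fact~\ref{fact:prune}, the players can privately turn a $1/\poly(s)$-Nash equilibrium into a well-supported one of the required accuracy. Each announces her played wire closest to the output, which identifies $w$. The owner of $w'$ then announces it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:pot}]
Take $\varphi$ from Fact~\ref{fact:pr}, with $n=N^{\Omega(1)}$. By Lemma~\ref{lem:kw}, a \PPAD\ protocol of cost $c$ for potential games gives one of cost $c'=c+O(\log N)$ for the Karchmer--Wigderson problem of $\varphi$. We convert it into a span program, as in~\cite{Gal,GKRS}.

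Call $v$ \emph{terminal} if $v\ne v_0$ and $v$ has degree one, or if $v=v_0$ and $v$ does not have degree one. On every input the number of terminal vertices is odd, and their answers are correct. Whether $v$ is terminal is decided by running $\Pi_v$, $\Pi_{s(v)}$ and $\Pi_{p(v)}$. The transcripts that declare a vertex terminal give at most $2^{3c'}$ rectangles $\mathcal X\times\mathcal Y$. These cover each input an odd number of times, and each has an answer $i$ that is correct throughout the rectangle.

For each rectangle take the indicator vector of $\mathcal Y$ in $\mathbb F_2^{\varphi^{-1}(0)}$, labeled by its answer. Let the target be the all-ones vector. If $\varphi(X)=1$, the vectors of the rectangles with $X\in\mathcal X$ are available and sum to the target. If $\varphi(Y)=0$, every available vector vanishes in coordinate $Y$. So this span program computes $\varphi$, and Fact~\ref{fact:pr} gives $c'=N^{\Omega(1)}$.
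\end{proof}

\appendix
\section{Proof of Proposition~\ref{pro:many}}\label{ap:many}

Let $k=\lfloor\beta^2/6\rfloor+1$. Let $A=B$ be the $N\times N$ corner of an infinite array of independent uniform bits, and let $M$ be its $k\times k$ corner. By Lemma~\ref{lem:vertex} and symmetry, the expected number of equilibria with supports of size $k$ is
\[
E_N=\binom Nk^2\beta^{2k-2}\ \Ex\Big[D(M)^2\prod_{a\le k}p_a(y)\prod_{b\le k}q_b(x)\Big],
\]
where $x$ and $y$ are independent and uniform in $\Delta([k])$.

Let $\psi(s)=(1+e^s)/2$. By the law of large numbers, as $N\to\infty$,
\[
N^{2k}\prod_{a\le k}p_a(y)\prod_{b\le k}q_b(x)\ \longrightarrow\ \prod_{a,b\le k}\frac{e^{\beta(x_a+y_b)M_{ab}}}{\psi(\beta x_a)\psi(\beta y_b)}\ \ge\ \prod_{a,b\le k}\frac{e^{\beta(x_a+y_b)M_{ab}}}{\psi(\beta(x_a+y_b))}
\]
almost surely. The inequality uses $\psi(s)\psi(t)\le\psi(s+t)$ for $s,t\ge0$. The right-hand side is the density of a tilted law of $M$, under which the entries are independent and $M_{ab}=1$ with odds $e^{\beta(x_a+y_b)}$.

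For small $\sigma$, all the coordinates of $x$ and $y$ are at most $\sigma/2$ with probability at least $1-2k(1-\sigma/2)^{k-1}\ge1/2$. In this case every tilted entry has variance at least $e/(1+e)^2\ge1/6$.

The polynomial $D(M)$ is multilinear of degree $k-1$, and it has at least $(k-1)!$ monomials of this degree with coefficient $\pm1$. Rewrite it in the centered entries. The top-degree coefficients do not change, and distinct monomials become orthogonal. So the tilted expectation of $D(M)^2$ is at least $(k-1)!\,6^{-(k-1)}$. By Fatou's lemma,
\[
\liminf_{N\to\infty}E_N\ \ge\ \frac1{2k^2}\cdot\frac{(\beta^2/6)^{k-1}}{(k-1)!}\ \ge\ \frac1{2k^2}\cdot\frac{(k-1)^{k-1}}{(k-1)!}\ =\ e^{(1-o(1))\beta^2/6},
\]
where $o(1)$ refers to $\sigma\to0$. For small $\sigma$ and large $N$ we get $E_N\ge e^{\beta^2/7}$, and some realization of $A$ attains at least this average. \qed

\end{document}
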